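# The Derrida–Mottishaw conjecture for branching random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample two particles from the Gibbs measure on generation $n$ of a branching random walk, at or below the critical temperature. Their overlap concentrates on $\{0,1\}$. Derrida and Mottishaw conjectured in 2016 that the mass in between has order $n^{-1/2}$ and an explicit universal density. We prove this for non-lattice branching random walks with finite mean offspring, under the minimal moment conditions for the derivative martingale. We obtain the asymptotic probability of each individual splitting generation. We also treat the critical window and the two leftmost particles. For any number of samples, we show that the first correction to one-step replica symmetry breaking is a single merger with Bolthausen–Sznitman rates.

## 1. Introduction

Let $(V(u))$ be a branching random walk on $\mathbb R$ started from $0$. Write $|u|$ for the generation of $u$, and $u\wedge v$ for the most recent common ancestor of $u$ and $v$. Let $N$ be the number of children of the root, and put
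$$X=\sum_{|u|=1}e^{-V(u)},\qquad \tilde X=\sum_{|u|=1}V(u)^+e^{-V(u)} .$$
We assume the following throughout.

* **(A1)** $1<\mathbf EN<\infty$, and no set $a+b\mathbb Z$ almost surely contains all first-generation positions.
* **(A2)** $\mathbf EX=1$, $\ \mathbf E\sum_{|u|=1}V(u)e^{-V(u)}=0$, and $\sigma^2:=\mathbf E\sum_{|u|=1}V(u)^2e^{-V(u)}<\infty$.
* **(A3)** $\mathbf E[X\log_+^2X]+\mathbf E[\tilde X\log_+\tilde X]<\infty$.

These are the assumptions of Chen, Madaule and Mallein [CMM], together with $\mathbf EN<\infty$. Given (A2), condition (A3) is necessary for the derivative martingale to have a non-zero limit [C].

Let $\mathcal S$ be the survival event and $\mathbf P^*=\mathbf P(\cdot\mid\mathcal S)$. The Gibbs measure on generation $n$ is
$$\nu_{n,\beta}(u)=\frac{e^{-\beta V(u)}}{W_{n,\beta}},\qquad W_{n,\beta}=\sum_{|u|=n}e^{-\beta V(u)} .$$
The critical inverse temperature is $\beta=1$. Given the tree, let $u_1,u_2,\dots$ be independent samples from $\nu_{n,\beta}$.

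### Previous results

Derrida and Spohn [DS] predicted that for $\beta\ge1$ the law of the overlap $|u_1\wedge u_2|/n$ tends to $\beta^{-1}\delta_0+(1-\beta^{-1})\delta_1$. This was proved for Gaussian models by Bovier and Kurkova [BoK] and Jagannath [J]. For general branching random walks, [CMM] proved a version for the splitting time of the two trajectories. The full statement is due to Madaule [M2] for $\beta=1$, Mallein [Mal] for $\beta>1$, and Pain [P] for $\beta\to1$.

These theorems show that intermediate overlaps have vanishing probability. Derrida and Mottishaw [DM] conjectured the exact asymptotics: for $0<a<b<1$,
$$\mathbf P^*\Big(\frac{|u_1\wedge u_2|}{n}\in[a,b]\Big)\sim\frac1{\beta\sqrt{2\pi\sigma^2n}}\int_a^b\frac{dq}{q^{3/2}(1-q)^{\chi}},\qquad \chi=\begin{cases}3/2,&\beta>1,\\ 1/2,&\beta=1.\end{cases}\tag{1.1}$$
Their evidence was numerical, together with an approximation by the generalized random energy model. Mueller and Munier [MM] related the same law to rapidity gaps in diffractive scattering. Chataignier and Pain [CP] studied the analogous question for branching Brownian motion at high temperature, and record (1.1) as a conjecture. To my knowledge it had not been proved for any branching random walk, or for branching Brownian motion.

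### New results

Put $\Phi(\theta)=\int_0^\infty s\,e^{-s^2/2-\sigma\theta s}\,ds$.

**Theorem 1.** *The following hold as $\min(k,n-k)\to\infty$.*

1. *For fixed $\beta>1$,*
$$\mathbf P^*(|u_1\wedge u_2|=k)\sim\frac1{\beta\sqrt{2\pi\sigma^2}}\Big(\frac n{k(n-k)}\Big)^{3/2}.$$
2. *For $\beta=1+\theta/\sqrt n$ with fixed $\theta\ge0$,*
$$\mathbf P^*(|u_1\wedge u_2|=k)\sim\frac1{\sqrt{2\pi\sigma^2}}\;\frac{n^{1/2}}{k^{3/2}(n-k)^{1/2}}\;\frac{\Phi(\theta\sqrt{1-k/n})}{\Phi(\theta)}.$$
3. *If instead $u_1,u_2$ are the two leftmost particles of generation $n$, with ties broken at random, then*
$$\mathbf P^*(|u_1\wedge u_2|=k)=\frac{\mathbf E[1-e^{-\Delta}]+o(1)}{\sqrt{2\pi\sigma^2}}\Big(\frac n{k(n-k)}\Big)^{3/2}.$$
*Here $\Delta\in[0,\infty]$ is the gap between the first two atoms of the decoration of the limiting extremal process.*

Summing part 1, or part 2 with $\theta=0$, over $k\in[an,bn]$ proves (1.1).

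For $r$ samples, let $\Pi_t$ be the partition of $\{1,\dots,r\}$ according to the ancestors of $u_1,\dots,u_r$ in generation $t$. With $\alpha=1/\beta$, put $\omega_s=\alpha\prod_{i=1}^{s-1}(i-\alpha)$. For a partition $\pi$ with $b$ blocks, put
$$\omega(\pi)=\prod_{B\in\pi}\omega_{|B|},\qquad \mathrm{PD}(\pi)=\beta\,\frac{(b-1)!}{(r-1)!}\,\omega(\pi),\qquad \lambda_{b,\ell}=\frac{(\ell-2)!\,(b-\ell)!}{(b-1)!}.$$
Then $\mathrm{PD}$ is the law of the Poisson–Dirichlet$(\alpha,0)$ partition [Pit], which consists of singletons when $\beta=1$. The $\lambda_{b,\ell}$ are the merger rates of the Bolthausen–Sznitman coalescent [BS].

**Theorem 2.** *Fix $\beta\ge1$ and $r\ge2$. Let $L\to\infty$ with $2L\le\min(k,n-k)$. Let $\pi$ have $b$ blocks, with $1$ and $2$ in different blocks. Let $\pi'$ be obtained by merging $\ell$ blocks of $\pi$, including those of $1$ and $2$. Then*
$$\mathbf P^*\Big(\Pi\equiv\pi'\text{ on }[L,k-L],\ \ \Pi\equiv\pi\text{ on }[k+L,n-L]\ \Big|\ |u_1\wedge u_2|=k\Big)\longrightarrow\beta\,\mathrm{PD}(\pi)\,\lambda_{b,\ell}.$$
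*These limits sum to one over all such pairs $(\pi,\pi')$.*

The same rates were predicted for branching random walks with selection in [BDMM].

**Corollary 3.** *(a) Conjecture (1.1) holds for binary branching Brownian motion.*

*(b) On the binary tree with i.i.d. Gaussian increments, for $\beta>1$ and $0<q<1$,*
$$\mathbf P(|u_1\wedge u_2|\ge qn)=1-\frac1\beta+\frac1\beta\sqrt{\frac2{\pi\sigma^2n}}\;\frac{1-2q}{\sqrt{q(1-q)}}+o(n^{-1/2}).$$

The correction in (b) is proportional to the slope of the mean of the Brownian excursion, the limiting trajectory found in [CMM].

### Method

We start from a probabilistic form of the linearized recursion in [DM]. It expresses the splitting probability through a random walk that is killed when a side branch competes with the sampled particles. Section 3 proves a local limit theorem for such walks.

The resulting constant involves two model-dependent harmonic functions. Section 4 identifies one of them and eliminates the other by an exact sum rule. This is the source of universality. Sections 5–7 finish the proofs.

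## 2. Known inputs and a general statement

We use the following results, all valid under (A1)–(A3).

**(I1)** [BK, A] Almost surely $W_{j,1}\to0$ and $\sum_{|u|=j}V(u)e^{-V(u)}\to Z$, with $\{Z>0\}=\mathcal S$. For each $j$ we have $Z=\sum_{|u|=j}e^{-V(u)}Z_u$, where the $Z_u$ are independent copies of $Z$ given the first $j$ generations. Also $\mathbf P(\inf_uV(u)<-x)\le e^{-x}$.

**(I2)** [BIM, Theorem 2.1] $\mathbf E[Z;Z\le t]\sim\log t$ as $t\to\infty$.

**(I3)** [AS; P, Theorem 1.1] If $\theta_j\ge0$ and $\theta_j\to\theta<\infty$, then $\sqrt j\,W_{j,1+\theta_j/\sqrt j}\to\sqrt{2/(\pi\sigma^2)}\,\Phi(\theta)Z$ in probability.

**(I4)** [M1, Proposition 2.1 and Theorem 2.3] For $\beta>1$ there are $C,C_\beta>0$ such that, for all real $x$ and all $t>0$,
$$\mathbf P(j^{3\beta/2}W_{j,\beta}\ge e^{\beta x})\le C(1+x^+)e^{-x},\qquad \mathbf Ee^{-tj^{3\beta/2}W_{j,\beta}}\to\mathbf Ee^{-C_\beta t^{1/\beta}Z}.$$

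**(I5)** [M1, Theorem 1.1] The point process $\sum_{|u|=j}\delta_{V(u)-\frac32\log j}$ converges in law for the vague topology. The limit is a Cox process of intensity $c_*Ze^tdt$, in which each atom is replaced by a shifted independent copy of a point process whose minimum is $0$. This point process is called the decoration.

Put
$$\phi(x)=\mathbf E\exp(-Ze^{-x}),\qquad q_0=\phi(-\infty)=1-\mathbf P(\mathcal S).$$
Supercriticality gives $\mathbf E[Nq_0^{N-1}]<1$.

From now on, limits are taken along an arbitrary sequence of pairs $(n,k)$ with $k\to\infty$ and $m:=n-k\to\infty$. Inequalities are asserted far enough along this sequence.

### Marks

Cut the tree at depth $j$. Attach to each leaf an independent point process of *marks*, translated by the position of the leaf. Each leaf has at least one mark, and finitely many in every left half-line. The law of the marks may vary along our sequence, but does not depend on $j$.

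Given constants $b_j$, let $\mathcal N_j(x)$ count the marks in $(-\infty,b_j-x]$, and put $F_j(x)=\mathbf P(\mathcal N_j(x)=0)$. Suppose that the following hold uniformly in $m-1\le j\le n$.

* **(M1)** $|b_{j+1}-b_j|\le C/j$ when $j<n$.
* **(M2)** $1-F_j(x)\le C(1+x^+)e^{-x}$ for all $x$.
* **(M3)** For each $x$, $F_j(x)\to\phi(x)$ and $\mathbf P(\mathcal N_j(x)=1)\to\gamma\phi'(x)$, where $\gamma\ge0$ is a constant.

Since $\mathcal N_j(x)$ is monotone in $x$, the convergence in (M3) is locally uniform. Define
$$c_{n,k}=\frac{e^{b_n-b_m}}{\sqrt{2\pi\sigma^2}\;k^{3/2}} .$$

**Theorem 4.** *Assume (M1)–(M3). Let $u_1,u_2$ be the leaves carrying the two lowest marks in the tree of depth $n$, with ties broken at random. Then*
$$\mathbf P(|u_1\wedge u_2|=k)=(\gamma+o(1))\,\mathbf P(\mathcal S)\,c_{n,k}.$$

The probability of reaching generation $n$ and later dying out is exponentially small, whereas $c_{n,k}\ge n^{-C}$. Passing to $\mathbf P^*$ therefore just removes the factor $\mathbf P(\mathcal S)$.

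### Proof of Theorem 1 from Theorem 4

For parts 1 and 2, let the marks of a leaf form a Poisson process of intensity $\beta e^{\beta t}dt$. The leaves carrying the successive marks are then independent samples from $\nu_{n,\beta}$. Given the tree, $\mathcal N_j(x)$ is Poisson with mean $e^{-\beta x}\tilde W_j$, where $\tilde W_j=e^{\beta b_j}W_{j,\beta}$. Hence
$$F_j(x)=\mathbf E\exp(-e^{-\beta x}\tilde W_j),\qquad \mathbf P(\mathcal N_j(x)=1)=F_j'(x)/\beta .$$
Convergence of Laplace transforms implies convergence of their derivatives. So (M3), with $\gamma=\lim1/\beta$, follows once $F_j\to\phi$.

*Part 1.* Take $b_j=\frac32\log j-\log C_\beta$. Then (I4) gives $F_j\to\phi$. It also gives (M2), because
$$1-F_j(x)=\int_0^\infty e^{-s}\,\mathbf P(\tilde W_j\ge se^{\beta x})\,ds\le Ce^{-x}\int_0^\infty(1+x^++\log_+s)\,s^{-1/\beta}e^{-s}ds .$$

*Part 2.* Take $e^{-b_j}=\sqrt{2/(\pi\sigma^2j)}\,\Phi(\theta\sqrt{j/n})$. Then (M1) holds and $(\beta-1)b_j\to0$. By (I3), $\tilde W_j\to Z$ in probability, uniformly in $m-1\le j\le n$.

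For (M2), let $x\ge0$ and discard the event $\{\inf V<-x\}$. On its complement, $e^{-\beta(x+V(u))}\le e^{-x-V(u)}$. The many-to-one formula, whose walk $S$ is centred with variance $\sigma^2$, and the ballot bound give
$$1-F_j(x)\le e^{-x}+C\sqrt j\,e^{-x}\,\mathbf P\big(\min_{i\le j}S_i\ge-x\big)\le C(1+x)e^{-x}.$$

*Part 3.* Put one mark at each leaf and take $b_j=\frac32\log j-\log c_*$. The tail bound in (I4) implies (M2). Together with (I5), this gives convergence in law of $\mathcal N_j(x)$.

In the limit, given $Z$, the number of decorations reaching $(-\infty,-x]$ is Poisson with mean $Ze^{-x}$. The first atom of each lies a standard exponential distance below $-x$. Thus (M3) holds with $\gamma=\mathbf E[1-e^{-\Delta}]$. ∎

## 3. Random walks with soft killing

The arguments here adapt methods for walks killed at a hard boundary; see in particular [AS, DW, DSW].

An *array* consists of numbers $d_i$ and independent pairs $(\xi_i,\eta_i)\in\mathbb R\times[-\infty,\infty)$, for $i\ge0$. The $\xi_i$ have a fixed centred non-lattice law of variance $\sigma^2$. Within a pair, $\xi_i$ and $\eta_i$ may be dependent. Under $\mathbf P_y$, set
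$$Y_0=y,\qquad Y_{i+1}=Y_i+\xi_i+d_i,\qquad E_j=\{Y_i>\eta_i\text{ for all }i<j\}.$$
Define $\tau$ by $\{\tau>j\}=E_j$. It is a stopping time for the filtration $\sigma(\xi_i,\eta_i:i<j)$.

Put $\Theta_i=1+|\xi_i|+|d_i|+\eta_i^+$. The array is *admissible* if there are $C_0,A,\delta>0$ and a square-integrable variable $\Theta$ such that, for all $i$,
$$|d_i|\le\frac{C_0}{1+i},\qquad \mathbf P(\eta_i\ge-A)\ge\delta,\qquad \Theta_i\text{ is stochastically dominated by }\Theta .$$
Constants depend only on these data and on the law of $\xi_0$. The data are kept fixed along sequences of arrays. Finite arrays are extended admissibly.

The path read backwards from time $j$ is driven by the *reversed array*
$$\xi_i^*=-\xi_{j-1-i},\qquad d_i^*=-d_{j-1-i},\qquad \eta_i^*=(\eta+\xi+d)_{j-1-i}.$$
The survival conditions for the two paths are the same. The first half of the reversed array is admissible, with new data independent of $j$.

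We use Stone's local limit theorem [St]. For a sum of $j$ of the $\xi_i$, it says that the probability of an interval equals the corresponding Gaussian probability plus $o(j^{-1/2})$, uniformly over intervals of bounded length. In particular these probabilities are $O(j^{-1/2})$.

**Lemma 5.** *For an admissible array, $j\ge1$ and $t\ge1$,*
$$\mathbf P_y(E_j)\le C(1+y^+)j^{-1/2},\qquad \mathbf P_y(E_j,\,Y_j\le t)\le C(1+y^+)\,t^2j^{-3/2}.$$

*Proof.* **Hard killing.** Let $y\ge0$ and $T=\min\{i:Y_i<0\}$. We claim that
$$\mathbf P_y(T>j)\le C(1+y)(1+j)^{-1/2}.\tag{3.1}$$
By monotonicity we may take $d_i=C_0/(1+i)$.

Let $R$ be the renewal function of the strict descending ladder heights of the walk with steps $\xi_i$, extended by zero to $(-\infty,0)$. For $z\ge0$ it satisfies $\mathbf ER(z+\xi_0)=R(z)$ and $R(z)\asymp1+z$ [Ko]. The function $\bar R(z)=\int_0^1R(z+s)\,ds$ shares these properties, and is nondecreasing and Lipschitz.

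Thus $a_j=\mathbf E_y[\bar R(Y_j);T>j]$ satisfies $a_{j+1}\le a_j+Cd_j\mathbf P_y(T>j)$. Harris's inequality and the central limit theorem give
$$a_j\ge\mathbf E_y[\bar R(Y_j)]\,\mathbf P_y(T>j)\ge c\sqrt{1+j}\;\mathbf P_y(T>j).$$
Hence $a_{j+1}\le(1+C(1+j)^{-3/2})a_j$. So $a_j\le C(1+y)$, and (3.1) follows.

**First bound.** Let $T_1<T_2<\cdots$ be the times at which $Y_i<-A$. At each of them the walk is killed with conditional probability at least $\delta$. It is therefore alive at time $T_\ell$ with probability at most $(1-\delta)^{\ell-1}$.

Since $Y_{T_\ell+1}+A\le\Theta_{T_\ell}$, (3.1) bounds the conditional probability of $T_{\ell+1}-T_\ell\ge s$ by $Cs^{-1/2}$. On $E_j$, either $T_1\ge j/2$, or some $T_\ell<j$ satisfies $T_{\ell+1}-T_\ell\ge j/(2\ell(\ell+1))$. Summing over $\ell$ gives the first bound.

**Second bound.** Cut the steps into three blocks of length about $j/3$. On $E_j\cap\{Y_j\in[z,z+1]\}$, the walk survives the first block, and the reversed walk started at $z+1$ survives the last block. Given these two blocks, the sum over the middle block must fall in a prescribed unit interval. Hence
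$$\mathbf P_y(E_j,\,Y_j\in[z,z+1])\le C(1+y^+)(1+z^+)j^{-3/2}.$$
Summing over $z$ handles the range $-A\le Y_j\le t$. The remainder $r_j=\mathbf P_y(E_j,Y_j<-A)$ satisfies
$$r_{j+1}\le(1-\delta)r_j+\mathbf P_y(E_j,\,-A\le Y_j\le\Theta_j)\le(1-\delta)r_j+C(1+y^+)(1+j)^{-3/2}.$$
Iterating finishes the proof. ∎

Put $\kappa_j(t)=\min\{(1+j)^{-1/2},\,t^2(1+j)^{-3/2}\}$. For $t\ge1$ we now have
$$\mathbf P_y(E_j,\,Y_j\le t)\le C(1+y^+)\kappa_j(t),\qquad\sum_{j\ge0}\kappa_j(t)\le Ct.\tag{3.2}$$

Next let $D_L=\sum_{i\ge L}\Theta_i\mathbf 1\{E_i,\,Y_i\le\Theta_i\}$. By (3.2) and dominated convergence,
$$\mathbf E_yD_L\le C(1+y^+)\,\mathbf E\Big[\Theta\sum_{i\ge L}\kappa_i(\Theta)\Big]\longrightarrow0\qquad(L\to\infty).$$
We have $Y_\tau^+\le D_0$ and $Y_{i+1}^--Y_i^-\le\Theta_i\mathbf 1\{Y_i\le\Theta_i\}$. So $|Y_\tau|$ and $\max_{j\le\tau}Y_j^-$ are both at most
$$|y|+D_0\le|y|+\Theta_0+\dots+\Theta_{L-1}+D_L.$$
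Consequently **$Y_\tau$ is uniformly integrable** over admissible arrays and bounded $y$.

Say that a sequence of admissible arrays *converges to* $(\xi,\eta)$ if, for each fixed $i$, $d_i\to0$ and $(\xi_i,\eta_i)\to(\xi,\eta)$ in law. We always assume that $\eta$ and $\eta+\xi$ have no atoms in $\mathbb R$.

The *limit array* consists of i.i.d. copies of $(\xi,\eta)$, with $d_i=0$. It is admissible. For this array, optional stopping and the bounds above give
$$h(y):=y-\mathbf E_yY_\tau=\lim_{j\to\infty}\mathbf E_y[Y_j^+;E_j].\tag{3.3}$$
Define $h^*$ in the same way from the pair $(-\xi,\eta+\xi)$.

**Lemma 6.** *Along a convergent sequence of arrays, let $j\to\infty$ and $y'\to y$. Then, weakly as finite measures,*
$$\sqrt j\;\mathbf P_{y'}\Big(E_j,\ \frac{Y_j}{\sigma\sqrt j}\in ds\Big)\longrightarrow\sqrt{\frac2{\pi\sigma^2}}\;h(y)\,se^{-s^2/2}\mathbf 1_{s>0}\,ds .$$
*Moreover $h$ is continuous, and $0\le h(y)\le C(1+y^+)$.*

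*Proof.* The times $\tau$ are tight by Lemma 5, and $\mathbf P(Y_i=\eta_i)=0$ in the limit array. Hence $(\tau,Y_\tau)$ converges in law to its counterpart for the limit array. With uniform integrability, this also shows that $h$ is continuous.

Let $\psi$ be smooth and odd, zero near $0$, and constant near $+\infty$. With $B$ a Brownian motion, set
$$G(t,z)=\mathbf E\psi(z+B_{1-t}),\qquad g(i,z)=\sigma\sqrt j\;G\big(i/j,\,z/(\sigma\sqrt j)\big).$$
The function $G$ solves the backward heat equation and has bounded derivatives. Taylor's formula therefore gives, uniformly in $z$ and $i<j$,
$$|\mathbf Eg(i+1,z+\xi_i+d_i)-g(i,z)|\le C|d_i|+\frac C{\sqrt j}\,\mathbf E\Big[\xi^2\min\Big(1,\frac{|\xi|}{\sqrt j}\Big)\Big]+\frac Cj=C|d_i|+o(j^{-1/2}).$$
Multiply by $\mathbf P_{y'}(E_i)\le C(1+i)^{-1/2}$ and sum over $i<j$. The terms with $d_i$ have sum $o(1)$ by dominated convergence. Thus
$$\mathbf E_{y'}\,g(\tau\wedge j,Y_{\tau\wedge j})=g(0,y')+o(1).$$

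Since $G(t,0)=0$, we have $|g(i,z)|\le C|z|$. For fixed $i$, $g(i,z)\to z\,\partial_zG(0,0)$ locally uniformly. Uniform integrability now gives
$$\sigma\sqrt j\;\mathbf E_{y'}\Big[\psi\Big(\frac{Y_j}{\sigma\sqrt j}\Big);E_j\Big]\to h(y)\,\partial_zG(0,0)=h(y)\sqrt{\frac2\pi}\int_0^\infty\psi(s)\,se^{-s^2/2}ds .$$
By Lemma 5, the measures in the statement give mass at most $C\varepsilon^2+o(1)$ to $(-\infty,\varepsilon]$. Weak convergence follows. The bound on $h$ then follows from Lemma 5. ∎

Applying Lemma 6 to the limit array, with domination from (3.2), gives
$$\lim_{t\to\infty}\frac1t\sum_{j\ge0}\mathbf P_y(E_j,\,Y_j\le t)=h(y)\int_0^\infty\sqrt{\frac2{\pi\sigma^2s}}\,\big(1-e^{-1/(2\sigma^2s)}\big)\,ds=\frac{2h(y)}{\sigma^2}.\tag{3.4}$$

**Lemma 7.** *Consider admissible arrays of length $k\to\infty$ that converge to $(\xi,\eta)$, and whose reversals converge to $(-\xi,\eta+\xi)$. If $y'\to y$ and $I$ is a bounded interval, then*
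$$k^{3/2}\,\mathbf P_{y'}(E_k,\,Y_k\in I)\longrightarrow\sqrt{\frac2\pi}\;\frac{h(y)}{\sigma^3}\int_Ih^*(x)\,dx .$$

*Proof.* Fix a small $\varepsilon>0$, and put $a=(1-\varepsilon)/2$ and $l=\lfloor ak\rfloor$. Cut the steps into blocks of lengths $l$, $k-2l$ and $l$. Let $E'$ be the event that no killing occurs in the two outer blocks. Let $E^*(x)$ be the event that the reversed walk started at $x$ survives $l$ steps, and let $Y^*(x)$ be its position at that time.

The event $E^*(x)$ increases with $x$. So, given the outer blocks, $E'\cap\{Y_k\in I\}$ requires the middle sum to lie in an interval of length at most $|I|$. The total drift in the middle block is $O(1)$.

Let $\varphi_v$ be the centred Gaussian density of variance $v$. Stone's theorem and Lemma 5 give
$$\mathbf P_{y'}(E',Y_k\in I)=\int_I\mathbf E_{y'}\big[\varphi_{\varepsilon\sigma^2k}(Y^*(x)-Y_l);\,E_l\cap E^*(x)\big]\,dx+o(k^{-3/2}).$$
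The outer blocks are independent. By Lemma 6, $k^{3/2}$ times this expression tends to
$$\frac{2h(y)}{\pi\sigma^3a}\;\mathbf E\varphi_\varepsilon\big(\sqrt a\,(\mathcal R-\mathcal R')\big)\int_Ih^*,$$
where $\mathcal R,\mathcal R'$ are independent with density $se^{-s^2/2}$. As $\varepsilon\to0$, the expectation tends to $\sqrt2\int_0^\infty s^2e^{-s^2}ds=\sqrt{2\pi}/4$. This gives the claimed constant.

It remains to bound the effect of killing in the middle block. Put $z=\varepsilon^{1/4}\sigma\sqrt k$. Since $\mathcal R'$ has a bounded density, the same computation shows that $Y_l\le z$ contributes at most $(C\sqrt\varepsilon+o(1))k^{-3/2}$.

Suppose that $Y_l>z$ and that killing occurs in the middle block. Then one half of this block contains either some $\eta_i\ge z/4$, or a partial sum of the $\xi_i$, counted from the start of that half, below $-z/4$. By $\mathbf E\Theta^2<\infty$ and Donsker's theorem, this has probability at most $Ce^{-c/\sqrt\varepsilon}+o(1)$. The other half contributes a factor $C/\sqrt{\varepsilon k}$ for the constraint $Y_k\in I$. The outer blocks contribute $C/k$.

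Both errors are negligible on the scale $k^{-3/2}$ as $\varepsilon\to0$. ∎

## 4. The walk along a line of descent, and a sum rule

Assume (M1)–(M3). Let $\hat{\mathbf P}$ be the size-biased law of the first generation with a distinguished child $u$, so that $\hat{\mathbf E}[G]=\mathbf E\sum_{|u|=1}e^{-V(u)}G(u)$.

Let $F(x)=\mathbf P(\zeta<x)$ for a variable $\zeta\in[-\infty,\infty)$. Give the siblings $v$ of $u$ independent copies $\zeta_v$ of $\zeta$, and set
$$\xi=-V(u),\qquad\eta=V(u)+\max_{v\ne u}\,(\zeta_v-V(v)).$$
We call this the *pair associated with $F$*. It satisfies
$$\hat{\mathbf E}[g(\xi);\eta<y]=\mathbf E\sum_{|u|=1}e^{-V(u)}g(-V(u))\prod_{v\ne u}F(y+V(v)-V(u)).\tag{4.1}$$

For $0\le i<k$, let $(\xi_i,\eta_i)$ be independent pairs associated with $F_{m+i}$, and put $d_i=b_{m+i+1}-b_{m+i}$. We call this the *tree array*. From now on $(\xi,\eta)$ is the pair associated with $\phi$.

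**The tree array satisfies the hypotheses of Lemma 7.** By (M3), $(\xi_i,\eta_i)\to(\xi,\eta)$ in law, uniformly in $i$. Since $\phi$ is continuous, $\eta$ and $\eta+\xi$ have no real atoms. Since $\mathbf P(N\ge2)>0$, $\eta$ is finite with positive probability. This gives the condition $\mathbf P(\eta_i\ge-A)\ge\delta$. The conditions on $d_i$ follow from (M1).

It remains to find $\Theta$. For $t\ge0$ put $\Gamma(t)=e^{-t}((1+t)X+\tilde X)$. For $F=F_j$ or $F=\phi$, (M2) gives
$$\sum_{|v|=1}\big(1-F(t+V(v))\big)\le C\,\Gamma(t).\tag{4.2}$$
So $\mathbf P(\eta_i+\xi_i\ge t)\le C\,\mathbf E[X\min(1,\Gamma(t))]$. Moreover,
$$\int_0^\infty t\,\mathbf E[X\min(1,\Gamma(t))]\,dt\le C+C\,\mathbf E[X\log_+^2(X+\tilde X)]<\infty .$$
Here we used (A3) and the inequality $X\log_+^2\tilde X\le4X\log_+^2X+C\tilde X$, obtained by comparing $\tilde X$ with $X^2$. This proves admissibility.

We also need
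$$J(t):=\mathbf E\min(1,\Gamma(t)^2),\qquad\int_0^\infty(1+t)e^tJ(t)\,dt<\infty.\tag{4.3}$$
To prove the bound, treat the two terms of $\Gamma$ separately, and split each integral where that term equals $1$. This gives $CX(1+\log_+^2X)$ and $C\tilde X(1+\log_+\tilde X)$ respectively. Both are integrable by (A3).

On $\mathcal S$ put $p_u=e^{-V(u)}Z_u/Z$, and put $p_u=0$ otherwise. Define
$$g_\ell(x)=e^x\,\mathbf E\big[(Ze^{-x})^\ell e^{-Ze^{-x}}\big],\qquad H_\ell(y)=\mathbf E\Big[\Big(1-\sum_{|u|=1}p_u^\ell\Big)(Ze^{-y})^\ell e^{-Ze^{-y}}\Big].$$
Note that $g_1=e^x\phi'$. The transition operators of the limit array and of its reversal are
$$Qf(y)=\mathbf E[f(y+\xi);\,y>\eta],\qquad Q^*g(x)=\mathbf E[g(x-\xi);\,x>\eta+\xi].$$
A change of variables shows that they are adjoint with respect to Lebesgue measure.

**Proposition 8.** *We have $h^*=g_1=Q^*g_1$. For $\ell\ge2$ we have $Q^{*j}g_\ell\to0$ pointwise, and*
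$$\frac2{\sigma^2}\int_{\mathbb R}e^yh(y)H_\ell(y)\,dy=(\ell-2)!\,.\tag{4.4}$$
*Finally, $\sum_{|u|=j}p_u^2\to0$ in probability.*

*Proof.* By the definition of the pair,
$$Q^*g(x)=\mathbf E\sum_{|u|=1}e^{-V(u)}g(x+V(u))\prod_{v\ne u}\phi(x+V(v)).$$
With the decomposition of $Z$ in (I1), this yields
$$Q^{*j}g_\ell(x)=e^x\,\mathbf E\Big[\sum_{|u|=j}p_u^\ell\;(Ze^{-x})^\ell e^{-Ze^{-x}}\Big].\tag{4.5}$$
In particular $Q^*g_1=g_1$ and $g_\ell-Q^*g_\ell=e^xH_\ell$.

For $\ell\ge2$, Fubini's theorem and (I2) give
$$\int_{-\infty}^tg_\ell=\int_0^\infty s^{\ell-2}e^{-s}\,\mathbf E[Z;Z\le se^t]\,ds\sim(\ell-2)!\;t\qquad(t\to\infty).\tag{4.6}$$
Since $g_1'=g_2$ and $g_1(-\infty)=0$, we get $g_1(x)\sim x$. For $\ell\ge2$ and $s\ge0$, we have $g_\ell(x+s)\ge e^{-(\ell-1)s}g_\ell(x)$. Hence $g_\ell(x)\le C\int_x^{x+1}g_\ell=o(x)$.

All the $g_\ell$ are bounded on left half-lines. So (3.3) for the reversed limit array gives $Q^{*j}g_1\to h^*$, and $Q^{*j}g_\ell\to0$ for $\ell\ge2$. This proves the first two assertions.

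By (4.5), $\mathbf E\sum_{|u|=j}p_u^2=\int e^{-x}Q^{*j}g_2\,dx$. This tends to zero by dominated convergence, which proves the last assertion.

For (4.4), iterate $g_\ell=Q^*g_\ell+e^xH_\ell$ to obtain $g_\ell=\sum_{j\ge0}Q^{*j}(e^xH_\ell)$. Integrating and using adjointness,
$$\int_{-\infty}^tg_\ell=\int_{\mathbb R}e^yH_\ell(y)\sum_{j\ge0}\mathbf P_y(E_j,\,Y_j\le t)\,dy,\tag{4.7}$$
where $\mathbf P_y$ refers to the limit array.

Give each child $u$ of the root a Poisson variable of mean $Z_ue^{-V(u)-y}$. Then $H_\ell(y)/\ell!$ is the probability that these variables sum to $\ell$ and at least two of them are non-zero. By (4.2), $H_\ell(y)\le CJ(y)$ for $y\ge0$. So $(1+y^+)e^yH_\ell(y)$ is integrable by (4.3).

Now divide (4.7) by $t$ and let $t\to\infty$. The left side tends to $(\ell-2)!$ by (4.6). By (3.2), (3.4) and dominated convergence, the right side tends to the left side of (4.4). ∎

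## 5. Proof of Theorem 4

For a bounded function $f$, define
$$\rho_{k,m}(y;f)=\mathbf E\sum_{|w|=k}f\big(y-V(w)+b_n-b_m\big)\prod_{|v|=k,\ v\ne w}F_m\big(y+V(v)-V(w)\big).$$
Given the first $k$ generations, the product is the probability that every mark outside the subtree of $w$ lies strictly above $V(w)+b_m-y$.

**Proposition 9.** *We have $\rho_{k,m}(y;1)\le Cc_{n,k}(1+y^+)e^{y^+}$. For bounded continuous $f$, locally uniformly in $y$,*
$$\frac{\rho_{k,m}(y;f)}{c_{n,k}}\longrightarrow\frac2{\sigma^2}\,e^yh(y)\int f\phi' .$$

*Proof.* Let $w_j$ be the ancestor of $w$ in generation $j$. Follow this line from $w$ back to the root, and put
$$Y_i=y+b_{m+i}-b_m+V(w_{k-i})-V(w).$$
The subtree of a sibling $v$ of $w_{k-i}$ has no mark at or below $V(w)+b_m-y$ with probability $F_{m+i}(Y_i+V(v)-V(w_{k-i}))$. Apply (4.1) in each generation, and use $V(w)=y+b_n-b_m-Y_k$. This gives the exact formula
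$$\rho_{k,m}(y;f)=e^{y+b_n-b_m}\;\mathbf E_y\big[e^{-Y_k}f(Y_k);E_k\big]\tag{5.1}$$
for the tree array. For compactly supported $f$, the limit now follows from Lemma 7 and $e^{-x}h^*(x)=\phi'(x)$. It remains to control large values of $|Y_k|$.

We have $\mathbf Ee^{-\xi}=\mathbf EN<\infty$. By (4.1) and dominated convergence, uniformly in $i$,
$$\mathbf E[e^{-\xi_i-d_i};\,\eta_i<-A]\longrightarrow\mathbf E\sum_{|u|=1}\prod_{v\ne u}\phi(-A+V(v)-V(u)).$$
As $A\to\infty$, the right side tends to $\mathbf E[Nq_0^{N-1}]<1$. Fix $A$ so that the left side is eventually at most some $\vartheta<1$.

By Lemma 5, $a_j=\mathbf E_y[e^{-Y_j};E_j]$ then satisfies
$$a_{j+1}\le\vartheta a_j+C\,\mathbf E_y[e^{-Y_j};E_j,\,Y_j\ge-A]\le\vartheta a_j+C(1+y^+)(1+j)^{-3/2}.$$
Hence $a_j\le C(1+y^++e^{-y})(1+j)^{-3/2}$. With (5.1), this proves the upper bound.

Now let $y$ stay bounded. By Lemma 5, the event $Y_k>K$ contributes at most $CK^2e^{-K}k^{-3/2}$ to $a_k$. For the event $Y_k<-K$, distinguish whether $Y_j<-A$ for all $k-L\le j<k$:
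$$\mathbf E_y[e^{-Y_k};E_k,\,Y_k<-K]\le\vartheta^La_{k-L}+\sum_{j=k-L}^{k-1}a_j\,\mathbf E\big[e^{-(Y_k-Y_j)};\,Y_k-Y_j<A-K\big].$$
Multiply by $k^{3/2}$ and let $k\to\infty$, then $K\to\infty$, then $L\to\infty$. The right side tends to zero, because $\mathbf Ee^{-\xi}<\infty$. ∎

Consider a tree of depth $m$. Let $B_m$ be the event that its two lowest marks descend from different children of the root. Let $b_m-U_m$ be the position of the second lowest mark.

Sum over the possible values $w$ of $u_1\wedge u_2$, and use the independence of the subtree of $w$. For every $\varepsilon>0$, this gives
$$\mathbf E[\rho_{k,m}(U_m;1);B_m]\le\mathbf P(|u_1\wedge u_2|=k)\le\mathbf E[\rho_{k,m}(U_m+\varepsilon;1);B_m].\tag{5.2}$$
The shift by $\varepsilon$ accounts for ties.

We claim that, weakly,
$$\mathbf P(B_m,\,U_m\in dy)\longrightarrow\gamma H_2(y)\,dy.\tag{5.3}$$

Condition on the first generation. Let $b_m-\zeta_u$ and $b_m-\zeta_u'$ be the two lowest marks descending from the child $u$. Set $\zeta_u$ or $\zeta'_u$ equal to $-\infty$ if the corresponding mark does not exist.

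By (M1) and (M3), the law of $\zeta_v$ restricted to $\mathbb R$ converges weakly to $\phi'(y+V(v))\,dy$. No mass is lost, since $\mathbf P(\zeta_v>-\infty)\to1-q_0$. As the limit has no atoms, the probability that a finite $\zeta_v$ equals $\zeta_u$ or $\zeta_u'$ for some $u\ne v$ tends to zero.

Apart from such ties, $B_m$ is the disjoint union over ordered pairs $u\ne v$ of the events
$$\{\zeta_u'<\zeta_v\le\zeta_u,\ \ \zeta_w<\zeta_v\text{ for all }w\ne u,v\}.$$
On this event $U_m=\zeta_v$. Also, $\mathbf P(\zeta_u'<y\le\zeta_u)\to\gamma\phi'(y+V(u))$ locally uniformly. Averaging over the first generation, the limiting density is
$$\gamma\,\mathbf E\sum_{u\ne v}\phi'(y+V(u))\,\phi'(y+V(v))\prod_{w\ne u,v}\phi(y+V(w)).$$
By (I1) this equals $\gamma H_2(y)$, which proves (5.3).

On $B_m\cap\{U_m\ge y\}$, at least two children have $\zeta_u\ge y$. By (4.2), this has probability at most $CJ(y)$ for $y\ge0$. By (4.3), the variables $(1+U_m^+)e^{U_m^+}\mathbf 1_{B_m}$ are therefore uniformly integrable.

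We can thus insert Proposition 9 and (5.3) into (5.2), and then let $\varepsilon\to0$:
$$\frac{\mathbf P(|u_1\wedge u_2|=k)}{c_{n,k}}\longrightarrow\gamma\Big(\int\phi'\Big)\,\frac2{\sigma^2}\int e^yh(y)H_2(y)\,dy=\gamma\,\mathbf P(\mathcal S).$$
The last equality is the sum rule (4.4). This proves Theorem 4, and hence Theorem 1. ∎

## 6. Proof of Theorem 2

Fix $\beta\ge1$, and use the Poisson marks and the constants $b_j$ from Section 2. In a tree of depth $j$, put $a_x(u)=e^{\beta(b_j-x-V(u))}$ and $A_x=\sum_{|u|=j}a_x(u)$. For a genealogical event $\mathcal A$ concerning $s$ leaves, define
$$\Lambda_j(x;\mathcal A)=\mathbf E\Big[e^{-A_x}\sum_{(v_1,\dots,v_s)\in\mathcal A}a_x(v_1)\cdots a_x(v_s)\Big].$$
These functions are bounded and Lipschitz, uniformly in $j$ and $\mathcal A$. When generation $j$ is non-empty, $\int A_x^se^{-A_x}dx=(s-1)!/\beta$. Hence
$$\mathbf P\big((u_1,\dots,u_s)\in\mathcal A\big)=\frac\beta{(s-1)!}\int\Lambda_j(x;\mathcal A)\,dx.\tag{6.1}$$

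**Lemma 10.** *Let $\mathcal A_i$ be the event that all $s$ leaves have the same ancestor in generation $i$. If $i\to\infty$ and $j-i\to\infty$, then $\Lambda_j(x;\mathcal A_i)\to\omega_s\phi'(x)$ locally uniformly.*

*Proof.* We have $\mathbf Ee^{-tA_x}\to\mathbf E\exp(-t^\alpha Ze^{-x})$. Differentiate $s$ times at $t=1$. Faà di Bruno's formula gives
$$\Lambda_j(x;\mathcal A_0)\to\sum_\pi\omega(\pi)\,e^{-x}g_{|\pi|}(x),$$
where $\pi$ runs over the partitions of $\{1,\dots,s\}$ and $|\pi|$ is the number of blocks. Conditioning on the first $K$ generations then gives
$$\Lambda_j(x;\mathcal A_K)\to\sum_\pi\omega(\pi)\,e^{-x}Q^{*K}g_{|\pi|}(x).$$
By Proposition 8, the right side tends to $\omega_s\phi'(x)$ as $K\to\infty$.

The difference $\Lambda_j(\cdot;\mathcal A_K)-\Lambda_j(\cdot;\mathcal A_i)$ is nonnegative. By (6.1) and Theorem 4, for large $K$ its integral is at most
$$C\,\mathbf P(K\le|u_1\wedge u_2|<i)\le C\sum_{K\le t<i}\big(t^{-3/2}+(j-t)^{-3/2}\big)\le CK^{-1/2}+o(1).$$
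Since the difference is uniformly Lipschitz, it is uniformly small. ∎

It suffices to prove the lower bound in Theorem 2. Indeed, the events for different pairs $(\pi,\pi')$ are disjoint, and the proposed limits sum to one, because
$$\sum_{\ell=2}^b\binom{b-2}{\ell-2}\lambda_{b,\ell}=1,\qquad\sum_{\pi\text{ separating }1,2}\mathrm{PD}(\pi)=\frac1\beta .$$

Let $\pi_{\rm in}$ consist of the $\ell$ merging blocks, and let $I$ be their union. Let $\pi_{\rm out}$ consist of the other blocks. For fixed $0\le i<K$, let $\mathcal B_{K,i}$ be the event that all of the following hold.

* Each block of $\pi$ has a common ancestor in generation $n-L$.
* The samples in $I$ have their most recent common ancestor $w$ in generation $k-i$, and $|u_1\wedge u_2|=k$.
* The blocks of $\pi_{\rm in}$ have distinct ancestors in generation $k-i+K$.
* The blocks of $\pi'$ have distinct ancestors in generation $K$.

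These events are disjoint for different $i$. Once $L\ge K$, they are contained in the event of Theorem 2 intersected with $\{|u_1\wedge u_2|=k\}$.

Apply (6.1), and decompose the tree at $w$ and at its ancestor $v$ in generation $K$. Translate the integration variable first to $z=x+V(v)+b_{n-K}-b_n$, and then to $y=x+V(w)+b_{m+i}-b_n$. The branching property gives
$$\mathbf P(\mathcal B_{K,i})=\frac\beta{(r-1)!}\int\rho_{k-i-K,\,m+i}(y;f_n)\,\psi_n(y)\,dy.\tag{6.2}$$
Here $\psi_n(y)$ is $\Lambda_{m+i}(y;\cdot)$ evaluated on the conditions imposed inside the subtree of $w$. The function $f_n(z)$ is the expected sum, over $|v|=K$, of the factors in $\Lambda_n$ coming from the other subtrees rooted in generation $K$. It is bounded by $C(\mathbf EN)^K$.

**The outer factor.** By Lemma 10, $f_n$ converges locally uniformly to the bounded continuous function
$$f^K(z)=\omega(\pi_{\rm out})\,\mathbf E\sum_{v,v_1,\dots,v_{b-\ell}}\ \prod_{a=1}^{b-\ell}\phi'(z+V(v_a)-V(v))\prod_{v'}\phi(z+V(v')-V(v)).$$
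The sum is over distinct vertices of generation $K$, and $v'$ runs over the remaining vertices of that generation. By (I1) and the last assertion of Proposition 8,
$$\int f^K\phi'=\omega(\pi_{\rm out})\,(b-\ell)!\;\mathbf E\sum_{v,v_1,\dots,v_{b-\ell}}p_vp_{v_1}\cdots p_{v_{b-\ell}}\ \xrightarrow[K\to\infty]{}\ \omega(\pi_{\rm out})\,(b-\ell)!\;\mathbf P(\mathcal S).$$

**The inner factor.** In the same way, $\psi_n$ converges to
$$\psi^{K,i}(y)=\omega(\pi_{\rm in})\,\mathbf E\Big[(Ze^{-y})^\ell e^{-Ze^{-y}}\sum p_{v_1}\cdots p_{v_\ell}\Big].$$
This sum is over distinct vertices of generation $K$ whose most recent common ancestor is the root, and which satisfy $|v_1\wedge v_2|=i$. Again by Proposition 8, $\sum_{i<K}\psi^{K,i}\to\omega(\pi_{\rm in})H_\ell$ as $K\to\infty$.

**Conclusion.** We have $c_{n-K,\,k-i-K}\sim c_{n,k}$. Apply Proposition 9 and Fatou's lemma to (6.2), sum over $i$, and use (4.4):
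$$\liminf_{K\to\infty}\,\liminf\ \frac{\sum_{i<K}\mathbf P(\mathcal B_{K,i})}{c_{n,k}\,\mathbf P(\mathcal S)}\ge\frac{\beta\,\omega(\pi)}{(r-1)!}\,(b-\ell)!\,(\ell-2)!=\mathrm{PD}(\pi)\,\lambda_{b,\ell}.$$
Since $\mathbf P(|u_1\wedge u_2|=k)\sim\beta^{-1}c_{n,k}\mathbf P(\mathcal S)$, this is the required lower bound. Conditioning on $\mathcal S$ has a negligible effect, as noted after Theorem 4. ∎

## 7. Proof of Corollary 3

**(a)** Let $X_u(t)$ be binary branching Brownian motion with unit variance and branching rate. Observed at integer times, $V=2t-\sqrt2X_u(t)$ satisfies (A1)–(A3) with $\sigma^2=2$. Theorem 1 gives the result along integer times.

For $t=n+s$ with $0\le s<1$, give each leaf the Poisson marks of its descendants a time $s$ later. Keep the same $b_j$. By branching at time $s$, $F_j(x)$ is replaced by $\mathbf E\prod_vF_j(x+V(v))$, where the product is over the particles alive at time $s$.

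This operation fixes $\phi$. Uniformly in $s$, it preserves (M2) and the convergence to $\phi$. The second part of (M3) again follows by differentiating Laplace transforms. Theorem 4 allows the law of the marks to vary along the sequence, so it gives the result for real $t\to\infty$.

**(b)** By (A2), the increments have mean and variance $\sigma^2=2\log2$. Let $\nu(w)$ be the Gibbs mass of the descendants of $w$. Gaussian integration by parts gives
$$\mathbf EV(u_1)=\sum_{k=1}^n\sigma^2\Big(1-\beta\,\mathbf E\sum_{|w|=k}\nu(w)(1-\nu(w))\Big)=\beta\sigma^2\Big(\mathbf E|u_1\wedge u_2|-n\big(1-\tfrac1\beta\big)\Big).$$

For every $\beta\ge1$, we have $-\beta\,\mathbf E\min_{|u|=n}V(u)\le\mathbf E\log W_{n,\beta}\le0$. The expected minimum is $O(\log n)$ by [AR]. Convexity in $\beta$ therefore gives $\mathbf EV(u_1)=-\partial_\beta\mathbf E\log W_{n,\beta}=O(\log n)$ for $\beta>1$.

Write $P_k=\mathbf P(|u_1\wedge u_2|=k)$. The asymptotic formula in Theorem 1(1) is symmetric under $k\mapsto n-k$. Hence
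$$\mathbf E|u_1\wedge u_2|-n\,\mathbf P(|u_1\wedge u_2|\ge n/2)=\sum_{k<n/2}kP_k-\sum_{k\ge n/2}(n-k)P_k=o(\sqrt n).$$
This proves the case $q=1/2$. The general case follows from (1.1) and the identity
$$\int_q^{1/2}\frac{dx}{(x(1-x))^{3/2}}=\frac{2(1-2q)}{\sqrt{q(1-q)}}.\qquad∎$$

## References

* [A] E. Aïdékon, Convergence in law of the minimum of a branching random walk, *Ann. Probab.* 41 (2013).
* [AR] L. Addario-Berry, B. Reed, Minima in branching random walks, *Ann. Probab.* 37 (2009).
* [AS] E. Aïdékon, Z. Shi, The Seneta–Heyde scaling for the branching random walk, *Ann. Probab.* 42 (2014).
* [BDMM] É. Brunet, B. Derrida, A. H. Mueller, S. Munier, Effect of selection on ancestry, *Phys. Rev. E* 76 (2007).
* [BIM] D. Buraczewski, A. Iksanov, B. Mallein, On the derivative martingale in a branching random walk, *Ann. Probab.* 49 (2021); arXiv:2002.05215.
* [BK] J. D. Biggins, A. E. Kyprianou, Measure change in multitype branching, *Adv. Appl. Probab.* 36 (2004).
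* [BoK] A. Bovier, I. Kurkova, Derrida's generalized random energy models 2, *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).
* [BS] E. Bolthausen, A.-S. Sznitman, On Ruelle's probability cascades and an abstract cavity method, *Comm. Math. Phys.* 197 (1998).
* [C] X. Chen, A necessary and sufficient condition for the non-trivial limit of the derivative martingale in a branching random walk, *Adv. Appl. Probab.* 47 (2015).
* [CMM] X. Chen, T. Madaule, B. Mallein, On the trajectory of an individual chosen according to supercritical Gibbs measure in the branching random walk, *Stochastic Process. Appl.* 129 (2019).
* [CP] L. Chataignier, M. Pain, Asymptotics of the overlap distribution of branching Brownian motion at high temperature, *Ann. H. Lebesgue* 9 (2026), 371–421.
* [DM] B. Derrida, P. Mottishaw, On the genealogy of branching random walks and of directed polymers, *EPL* 115 (2016); arXiv:1607.06610.
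* [DS] B. Derrida, H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves, *J. Stat. Phys.* 51 (1988).
* [DSW] D. Denisov, A. Sakhanenko, V. Wachtel, First-passage times for random walks with nonidentically distributed increments, *Ann. Probab.* 46 (2018).
* [DW] D. Denisov, V. Wachtel, Random walks in cones, *Ann. Probab.* 43 (2015).
* [J] A. Jagannath, On the overlap distribution of branching random walks, *Electron. J. Probab.* 21 (2016).
* [Ko] M. V. Kozlov, On the asymptotic behavior of the probability of non-extinction for critical branching processes in a random environment, *Theory Probab. Appl.* 21 (1976).
* [M1] T. Madaule, Convergence in law for the branching random walk seen from its tip, *J. Theoret. Probab.* 30 (2017); arXiv:1107.2543.
* [M2] T. Madaule, First order transition for the branching random walk at the critical parameter, *Stochastic Process. Appl.* 126 (2016).
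* [Mal] B. Mallein, Genealogy of the extremal process of the branching random walk, *ALEA* 15 (2018).
* [MM] A. H. Mueller, S. Munier, Diffractive electron-nucleus scattering and ancestry in branching random walks, *Phys. Rev. Lett.* 121 (2018).
* [P] M. Pain, The near-critical Gibbs measure of the branching random walk, *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018).
* [Pit] J. Pitman, *Combinatorial Stochastic Processes*, Springer, 2006.
* [St] C. Stone, A local limit theorem for nonlattice multi-dimensional distribution functions, *Ann. Math. Statist.* 36 (1965).
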